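\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newcommand{\dem}{\noindent{\bf Proof. }}
\newcommand{\cqfd}{\hfill$\Box$\medskip}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\hn}{\mathbb H^n_\RR}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\Sys}{\mathscr S}
\newcommand{\PSL}{\operatorname{PSL}}

\title{On the Hausdorff dimension\\ of nonclassical Schottky groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a real number $s$ with $\frac12<s<1$, we construct nonclassical
Schottky groups of every rank at least $2$ whose limit sets have
Hausdorff dimension $s$. This answers a question of Kapovich in the
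negative, and contradicts a published theorem of Hou. We prove that
$\frac12$ is the exact threshold for groups of rank $2$ as the length
of their shortest closed geodesic tends to $0$. We also prove that, in
every rank and every dimension, a finitely generated discrete free
group with critical exponent less than $\frac1{12}$ is a classical
Schottky group.
\end{abstract}

\section{Introduction}
\label{sect:intro}

In the terminology of A.~Marden \cite{Mar}, a Schottky group is {\it
classical} if, for some choice of its free generators, the discs that
they pair may be taken to be round.

Marden proved that nonclassical Schottky groups exist, and Yamamoto
\cite{Yam} gave an explicit example, whereas every Fuchsian Schottky
group is classical \cite{But}. The Hausdorff dimension of the limit
set, which equals the critical exponent $\delta_\Ga$ of the Schottky
group $\Ga$, has long been used to separate the two kinds of
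groups. By the works of Phillips-Sarnak \cite{PS} and Doyle
\cite{Doy}, a Schottky group whose exponent is close enough to the
dimension of the ambient sphere is not classical. At the other end,
Hou \cite{Hou1,Hou2} showed that the Schottky subgroups of
$\PSL_2(\CC)$ with small enough exponent are classical; see
\cite{Hou5} for his recent work in higher dimension.

How small the exponent needs to be is the subject of the second half
of a problem of Kapovich \cite[Problem~1.6]{Kap}. He asked whether a
finitely generated discrete group $\Ga$ of isometries of the real
hyperbolic space $\hn$ with $\delta_\Ga<1$ has to be geometrically
finite, and whether it has to be a classical Schottky-type
group. After the partial result \cite{LW1}, the first question has
just received a positive answer \cite{LW2,Hou4}. For $n=3$, a positive
answer to the second one is asserted in \cite[Theo.~1.1]{Hou3}, and
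used in \cite[Coro.~1.9]{Hou4}: it is stated there that every Schottky
group of Hausdorff dimension less than $1$ is classical.

In this paper, we show that this statement is false, and that the
answer to the second question is negative for every $n\geq 3$, already
for groups without parabolic or elliptic elements. The word classical
has throughout its usual meaning for such groups (see Section
\ref{sect:background} for the definitions).

\begin{theo}\label{theo:main}
Let $s\in\;]\frac12,1[$, and let $g\geq 2$ and $m\geq 1$ be
integers. There exists a Schottky group of rank $g$ in $\PSL_2(\CC)$,
whose limit set has Hausdorff dimension $s$, which is not classical
and has no classical subgroup of index at most $m$. The same holds for
its Poincar\'e extension to $\hn$, for every $n\geq 3$.
\end{theo}

The groups are explicit (see Theorem \ref{theo:family}), and the
verification is elementary. Let us record one of them.

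\begin{coro}\label{coro:example}
With $N=10001$, the homographies
$$
z\mapsto e^{\frac{1}{N^2}+\frac{2i\pi}{N}}\,z
\qquad\text{and}\qquad
z\mapsto 1-\frac{10^{-14}}{z+1}
$$
generate a nonclassical Schottky group whose limit set has Hausdorff
dimension at most $\frac34$.
\end{coro}

Our examples contain a loxodromic element whose translation length
$\ell$ is small, and much smaller than its rotation angle. It has been
known since J{\o}rgensen \cite{Jor} that the orbits of such an element
look locally like lattices of rank $2$. They leave room for discs of
radius about $\sqrt\ell$, while a fundamental domain bounded by two
circles leaves room only for discs of radius about $\ell$. A second
generator pairing two discs of intermediate radius $r$ then gives a
nonclassical group, of dimension close to $\frac{\ln\ell}{2\ln r}$.

The number $\frac12$ that appears in this way cannot be improved by
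any other degeneration of a closed geodesic in rank $2$. For
$\epsilon>0$, let $\delta_n(\epsilon)$ be the infimum of the critical
exponents of the discrete free groups of rank $2$ of isometries of
$\hn$ that are not classical Schottky groups and that contain a
loxodromic element of translation length at most $\epsilon$.

\begin{theo}\label{theo:sharp}
We have $\displaystyle\lim_{\epsilon\to0}\delta_n(\epsilon)=\frac12$,
uniformly in $n\geq 3$.
\end{theo}

Without any assumption on the rank or on the closed geodesics, we
obtain the following explicit form of the results of
\cite{Hou1,Hou2}, by an independent argument which is insensitive to
the dimension.

\begin{theo}\label{theo:small}
For every $n\geq 3$, every nontrivial finitely generated discrete free
group $\Ga$ of isometries of $\hn$ with $\delta_\Ga<\frac1{12}$ is a
classical Schottky group.
\end{theo}

Thus the infimum of the dimensions of all nonclassical Schottky groups
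lies between $\frac1{12}$ and $\frac12$. We do not determine it, and
we do not know whether it equals $\frac12$.

For the last two theorems, we minimize a variant of the Poincar\'e
series along each closed geodesic, and we cut along the perpendicular
hyperplane at a minimum point. Poincar\'e series and conformal
densities have been used as potentials, in order to bound homological
dimensions, in \cite{Kap} (following Besson, Courtois and Gallot) and
in \cite{CMW}.

Section \ref{sect:background} contains only standard material. We
construct the examples and prove that they are not classical in
Section \ref{sect:family}, and we estimate their dimensions in Section
\ref{sect:dimension}. Sections \ref{sect:balanced} and
\ref{sect:classical} are devoted to Theorems \ref{theo:sharp} and
\ref{theo:small}.

\section{Background on Schottky groups and systems of spheres}
\label{sect:background}

Let $n\geq 3$. A {\it sphere} will mean a round sphere of codimension
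$1$ in $\partial_\infty\hn$, that is, the boundary at infinity
$\partial_\infty H$ of a totally geodesic hyperplane $H$. Since $n\geq
3$, two hyperplanes whose spheres are disjoint have disjoint closures
in $\hn\cup\partial_\infty\hn$. We denote by $\ell(\ga)$ the
translation length of a loxodromic isometry $\ga$.

The {\it critical exponent} $\delta_\Ga$ of a discrete group $\Ga$ of
isometries of $\hn$ is the infimum of the $s>0$ such that
$\sum_{\ga\in\Ga}e^{-s\,d(o,\ga o)}$ converges, for any $o\in\hn$. A
parabolic isometry $\ga$ satisfies $d(o,\ga^ko)\leq 2\ln k+O(1)$. Hence
if $\Ga$ is torsion free and $\delta_\Ga<\frac12$, then every
nontrivial element of $\Ga$ is loxodromic.

The group $\Ga$ is a {\it classical Schottky group} of rank $g\geq 1$
if there are generators $\ga_1,\dots,\ga_g$ of $\Ga$ and pairwise
disjoint closed round balls $B_1^\pm,\dots,B_g^\pm$ in
$\partial_\infty\hn$ such that $\ga_i$ maps the complement of $B_i^-$
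onto the interior of $B_i^+$. A subgroup of $\PSL_2(\CC)$ is a {\it
Schottky group} if the same holds with closed Jordan domains in
$\CC\cup\{\infty\}$ instead of round balls. It is then discrete, free
on $\ga_1,\dots,\ga_g$, and its limit set $\Lambda$ is contained in
the union of the interiors of the $B_i^\pm$. Its finite index
subgroups are Schottky groups \cite{Mas}, with the same limit set. The
Hausdorff dimension $\dim\Lambda$ is equal to $\delta_\Ga$ \cite{Sul},
and it depends continuously on the generators of the Schottky group
\cite{AR}.

A {\it system of spheres} for $\Ga$ is a $\Ga$-invariant set $\Sys$ of
pairwise disjoint spheres. We say that $\Sys$ {\it cuts} a loxodromic
element $\ga$ if the two fixed points of $\ga$ lie in different
components of the complement of some sphere in $\Sys$. The following
consequence of being classical does not refer to a choice of
generators.

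\begin{lemm}\label{lem:classicalcuts}
A classical Schottky group has a system of spheres which cuts all its
nontrivial elements.
\end{lemm}

\dem Let $B(\ga_i^{\pm1})=B_i^\pm$, and for every nonempty reduced word
$w=w_1\cdots w_k$ in the $\ga_i^{\pm1}$, let $B(w)=w_1\cdots
w_{k-1}B(w_k)$. If $w$ is a proper prefix of $w'$, then $B(w')$ lies in
the interior of $B(w)$. If neither word is a prefix of the other, then
the two balls are disjoint. Hence the spheres $\partial B(w)$ are
pairwise disjoint, and they form an invariant set since $\ga_i\,\partial
B_i^-=\partial B_i^+$.

If $w$ is cyclically reduced, then the balls $B(w_1)$ and
$B(w_k^{-1})$ are disjoint, and they are mapped into their own
interiors by $w$ and by $w^{-1}$ respectively. Therefore $\partial
B(w_1)$ separates the fixed points of $w$. Every nontrivial element is
conjugate to such a word. \cqfd

We will need a converse. Let us call a (possibly empty) system $\Sys$
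{\it tame} if it consists of finitely many orbits, if its spheres have
trivial stabilizers, and if the hyperplanes that they bound form a
locally finite family in $\hn$. The components of the complement of
these hyperplanes are then the vertices of a tree $T_\Sys$ with set of
edges $\Sys$. The group $\Ga$ acts on this tree without inversions and
with trivial edge stabilizers (see \cite{Ser} for actions on trees).

\begin{lemm}\label{lem:tame}
Let $\Ga\neq\{1\}$ be a discrete group whose nontrivial elements are
loxodromic, and let $\Sys$ be a tame system of spheres for $\Ga$.

(1) A nontrivial element of $\Ga$ is cut by $\Sys$ if and only if it
fixes no vertex of $T_\Sys$.

(2) If $\Sys$ cuts all the nontrivial elements of $\Ga$, then $\Ga$ is a
classical Schottky group.
\end{lemm}

\dem (1) If $\ga$ preserves a component $Y$, then both its fixed points
are in the closure of $Y$, and no sphere of $\Sys$ separates
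them. Otherwise $\ga$ translates a line of $T_\Sys$. An edge of this
line bounds a closed ball $B$ that $\ga$ maps into its interior. One
fixed point of $\ga$ is then in the interior of $B$, and the other one
is outside $B$.

(2) By (1), the action on $T_\Sys$ is free. Let us remove from $\Sys$ the
spheres lying above a maximal subtree of the finite graph
$\Ga\backslash T_\Sys$. The action on the vertices of the new tree is
simply transitive. If $g$ orbits of spheres remain, a component $Y$ is
therefore bounded by $2g$ hyperplanes $H_i^\pm$, and $\Ga$ is generated
by elements $\ga_i$ such that $\ga_iH_i^-=H_i^+$ and such that
$\ga_iY$ is adjacent to $Y$ along $H_i^+$. We take for $B_i^\pm$ the
ball bounded by $\partial_\infty H_i^\pm$ on the side opposite to
$Y$. \cqfd

\section{Schottky groups with a short twisted geodesic}
\label{sect:family}

In this section and the next one, $N\geq 5$ is an odd integer and
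$0<r\leq\frac1{10N}$. Let
$$
\lambda=e^{\frac1{N^2}+\frac{2i\pi}{N}}\,,\qquad
a:z\mapsto\lambda z\,,\qquad b:z\mapsto 1-\frac{r^2}{z+1}\,,
$$
and let $\Ga_{N,r}$ be the subgroup of $\PSL_2(\CC)$ generated by $a$
and $b$. Note that $\ell(a)=N^{-2}$. With $\Delta=\{z\in\CC:|z-1|\leq
r\}$, the element $b$ maps the complement of $-\Delta$ onto the
interior of $\Delta$.

Consider the multiplicative group $P=\{\pm\lambda^k:k\in\ZZ\}$. The
arguments of its elements are the multiples of $\frac\pi N$. Since $N$
is odd, the numbers $\ln|p|$, for $p\in P$ with a given argument, form
a coset of $\frac1N\ZZ$, which is $\frac1N\ZZ$ itself for the argument
$0$. We claim that
\begin{equation}\label{eq:separation}
|p-1|\geq\frac{\max\{1,|p|\}}{2N}\geq 5\,r\max\{1,|p|\}
\qquad\text{for every } p\in P-\{1\}\,.
\end{equation}
Indeed, up to replacing $p$ by $p^{-1}$, we may assume that $|p|\leq
1$. If $p$ is a positive real number, then $|p-1|\geq1-e^{-1/N}\geq
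\frac1{2N}$, and otherwise $|p-1|\geq\sin\frac\pi N\geq\frac2N$. In
particular, the discs $p\Delta$ for $p\in P$ are pairwise disjoint.

\begin{lemm}\label{lem:schottky}
The group $\Ga_{N,r}$ is a Schottky group of rank $2$. Its limit set is
contained in the union of $\{0,\infty\}$ and of the interiors of the
discs $p\Delta$ for $p\in P$.
\end{lemm}

\dem The discs $\Delta$ and $-\Delta$ project to two disjoint embedded
discs in the torus $\CC^\times/\lambda^\ZZ$. By an isotopy of this
torus, we move the image of the unit circle off these two discs. The
new curve lifts to a Jordan curve $J$ surrounding $0$, such that $J$
and $\lambda J$ bound a fundamental annulus for $a$. The interior of
this annulus contains exactly one disc $\lambda^j\Delta$ and exactly
one disc $-\lambda^k\Delta$. These two discs are paired by
$a^jb\,a^{-k}$, and the inside of $J$ and the outside of $\lambda J$ are
paired by $a$. This proves the first assertion. The closed annulus
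with the two open discs removed does not meet the limit set, and
applying the powers of $a$ gives the second assertion. \cqfd

\begin{prop}\label{prop:nonclassical}
Let $m\geq 1$ be an integer such that $r\geq\frac{10\,m}{N^2}$. Then no
subgroup of index at most $m$ of $\Ga_{N,r}$ is a classical Schottky
group, in $\PSL_2(\CC)$ or after Poincar\'e extension to $\hn$.
\end{prop}

\dem Assume for a contradiction that such a subgroup $\Ga'$ is
classical in dimension $n$, and consider the system given by Lemma
\ref{lem:classicalcuts}. Those of its spheres that separate two points
of $\CC\cup\{\infty\}$ meet $\CC\cup\{\infty\}$ along circles. These
circles form a system $\Sys$ for $\Ga'$ in $\CC\cup\{\infty\}$, which
still cuts every nontrivial element.

Let $\eta=e^{m/N^2}-1$, so that $\eta\leq\frac{5m}{4N^2}\leq\frac r8$. We
start with an observation. Let $\mu=\lambda^j$ with $1\leq j\leq m$,
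and let $C$ be a circle separating $0$ from $\infty$ and disjoint from
$\mu\,C$. For $k\in\ZZ$, let $D_k$ be the closed disc in $\CC$ bounded by
$\mu^kC$, with center $c_k$ and radius $\varrho_k$. The discs $D_k$ and
$D_{k+1}$ contain $0$ and have disjoint boundaries, hence they are
nested, that is,
\begin{equation}\label{eq:nested}
|\mu-1|\,|c_k|=|c_{k+1}-c_k|<\varrho_{k+1}-\varrho_k\leq\eta\,\varrho_k\,.
\end{equation}
Since $|\mu-1|\geq 5r\geq40\,\eta$ by Equation \eqref{eq:separation}, we
obtain
\begin{equation}\label{eq:centered}
|c_k|\leq\frac{\varrho_k}{40}\,.
\end{equation}
The union of the discs $D_k$ is $\CC$, and their intersection is
$\{0\}$.

Now, there exist $j,j'\in\{1,\dots,m\}$ such that $a^j$ and
$b\,a^{j'}b^{-1}$ belong to $\Ga'$. Let $C\in\Sys$ separate the fixed
points of the first element, and let $b(C')\in\Sys$ separate those of
the second one. The observation applies to $(\lambda^j,C)$, giving
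discs $D_k$, and to $(\lambda^{j'},C')$, giving discs $D'_k$ with
centers $c'_k$ and radii $\varrho'_k$. All the circles $\partial D_k$ and
$b(\partial D'_k)$ belong to $\Sys$.

Let us first find a large circle of $\Sys$ in $\Delta$. The sequence
$u_k=\varrho'_k-|1+c'_k|$ increases from $-1$ to $+\infty$, and
$u_{k+1}-u_k\leq2\eta\varrho'_k$ by Equation \eqref{eq:nested}. Let $k$ be
the least integer with $u_k\geq r$. Since $u_{k-1}<r$, Equation
\eqref{eq:centered} gives $\varrho'_{k-1}\leq\frac{40}{39}(1+r)\leq2$, so
that
$$
r\leq u_k\leq r+4\eta\leq\frac{3r}2\,.
$$
The point $-1$ lies in $D'_k$, at distance $u_k$ from its boundary. We
have $|b(z)-1|\,|z+1|=r^2$. Therefore the image by $b$ of the closure of
the complement of $D'_k$ is a round disc $E$, contained in $\Delta$,
which contains $b(\infty)=1$ and a point at distance
$r^2/u_k\geq\frac{2r}3$ from $1$. The radius of $E$ is thus at least
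$\frac r3$.

On the other hand, the circle $\partial E\in\Sys$ does not separate $0$
from $\infty$. It is hence distinct, and thus disjoint, from all the
circles $\partial D_l$. So there is an integer $l$ such that $\partial
E\subset D_{l+1}-D_l$. Since $0\notin E$, the discs $E$ and $D_l$ are
disjoint, and both are contained in $D_{l+1}$. The sum of their radii
is therefore at most $\varrho_{l+1}$. As $1\notin D_l$, Equation
\eqref{eq:centered} gives $\varrho_l\leq2$, and the radius of $E$ is at
most
$$
\varrho_{l+1}-\varrho_l\leq2\eta\leq\frac r4\,.
$$
This is a contradiction. \cqfd

\noindent{\bf Remark. } The order of magnitude of the condition on $r$
is the right one. If $r\leq\frac1{3N^2}$, then the four circles
$|z|=e^{\pm1/(2N^2)}$ and $|z\pm1|=r$ show that $\Ga_{N,r}$ is
classical.

\section{Using iterated contractions to estimate dimensions}
\label{sect:dimension}

In this section, we describe the limit set $\Lambda$ of $\Ga_{N,r}$ by
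an infinite family of contractions of $\Delta$, in the manner of
\cite{MU}. Their ratios will be governed by the series
$$
Z(s)=\sum_{p\in P-\{1\}}\Big(\frac{|p|}{|p-1|^2}\Big)^s\,.
$$

\begin{lemm}\label{lem:Z}
For every $s\in[\frac12,1[$, we have
$\displaystyle Z(s)\leq\frac{8\,N^2}{(1-s)^2}$.
\end{lemm}

\dem If $p=e^{x+i\pi j/N}$ with $|j|\leq N$, then
$|p-1|^2/|p|=X(x)^2+Y_j^2$, where
$$
X(x)=2\sinh\frac{|x|}2\geq|x|\qquad\text{and}\qquad
Y_j=2\sin\frac{\pi|j|}{2N}\geq\frac{2|j|}N\,.
$$
Separating the cases $|x|\leq1$ and $|x|>1$, the terms with $j=0$
contribute at most
$$
2\sum_{k=1}^N\frac{N^2}{k^2}+2N\int_1^{+\infty}\frac{dx}{X(x)}
\leq\frac{\pi^2}3N^2+2N\ln\coth\frac14\leq4N^2\,.
$$
Let $j\neq0$. The function $F=(X^2+Y_j^2)^{-s}$ is even and decreases on
$[0,+\infty[$. Hence its sum over a coset of $\frac1N\ZZ$ is at most
$$
F(0)+N\int_\RR F\;\leq\;\frac{N^2}{2j^2}+N\,(2Y_j)^{-s}\int_\RR X^{-s}\,.
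$$
By the change of variable $y=e^{-|x|}$, we have
$$
\int_\RR X^{-s}=2\int_0^1y^{\frac s2-1}(1-y)^{-s}\,dy
\leq2\int_0^1\big(y^{\frac s2-1}+(1-y)^{-s}\big)\,dy\leq\frac6{1-s}\,.
$$
Furthermore, $\sum_{0<|j|\leq N}(2Y_j)^{-s}\leq2\sum_{j=1}^N(4j/N)^{-s}
\leq\frac N{1-s}$. Adding up, we obtain
$Z(s)\leq6N^2+\frac{6N^2}{(1-s)^2}$, and the result follows since
$(1-s)^{-2}\geq4$. \cqfd

\begin{prop}\label{prop:dimension}
Let $s\in[\frac12,1[$.

(1) If $8N^2(2r^2)^s\leq(1-s)^2$, then $\dim\Lambda\leq s$.

(2) If $N^2(r^2/12)^s\geq1$, then $\dim\Lambda\geq s$.
\end{prop}

\dem The map $z\mapsto-z$ commutes with $a$ and conjugates $b$ to
$b^{-1}$. Hence $\Lambda$ is invariant under $P$ and under the involution
$$
\iota:z\mapsto b(-z)=1+\frac{r^2}{z-1}\,,
$$
which exchanges the interior and the complement of $\Delta$. Let
$\Lambda_0=\Lambda\cap\Delta$. For $p\in P-\{1\}$, define
$\varphi_p:\Delta\to\Delta$ by $\varphi_p(z)=\iota(pz)$. These maps have
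pairwise disjoint images, and by Lemma \ref{lem:schottky}, we have
\begin{equation}\label{eq:selfsimilar}
\Lambda=\{0,\infty\}\cup\bigcup_{p\in P}p\Lambda_0\,,\qquad
\Lambda_0=\{\iota(0),\iota(\infty)\}\cup
\bigcup_{p\in P-\{1\}}\varphi_p(\Lambda_0)\,.
\end{equation}
In particular $\dim\Lambda=\dim\Lambda_0$. For $z\in\Delta$, Equation
\eqref{eq:separation} gives $|pz-p|\leq\frac15|p-1|$. Since
$|\varphi_p(z)-\varphi_p(w)|=\frac{r^2|p|\,|z-w|}{|pz-1|\,|pw-1|}$, we
have, for all distinct $z,w\in\Delta$,
\begin{equation}\label{eq:ratios}
\frac{r^2\,|p|}{2\,|p-1|^2}\leq\frac{|\varphi_p(z)-\varphi_p(w)|}{|z-w|}
\leq\frac{2\,r^2\,|p|}{|p-1|^2}\leq\frac2{25}\,.
\end{equation}

(1) Iterating Equation \eqref{eq:selfsimilar}, we see that, outside a
countable set, $\Lambda_0$ is covered for every $k$ by the sets
$\varphi_{p_1}\circ\dots\circ\varphi_{p_k}(\Delta)$. Their diameters tend
uniformly to $0$ as $k\to+\infty$. The sum of the $s$-th powers of these
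diameters is at most $(2r)^s\big((2r^2)^sZ(s)\big)^k$, which is bounded
by Lemma \ref{lem:Z}.

(2) Consider only the $N^2$ maps $\varphi_p$ with $p=\lambda^k$ and
$1\leq k\leq N^2$. Their attractor is contained in the nonempty compact
set $\Lambda_0$, which they map into itself. For these $p$, we have
$\frac{|p|}{|p-1|^2}\geq\frac e{(e+1)^2}\geq\frac16$. Recall (see
\cite[Prop.~9.7]{Fal}) that the attractor of $M$ contractions with
disjoint images, each of which multiplies distances by at least $c$,
has dimension at least $\frac{\ln M}{-\ln c}$. By Equation
\eqref{eq:ratios}, this applies with $M=N^2$ and $c=r^2/12$. \cqfd

\begin{theo}\label{theo:family}
Let $s\in\;]\frac12,1[$ and let $m\geq1$ be an integer. For every large
enough odd integer $N$, there exists $r$ such that the Schottky group
$\Ga_{N,r}$ has a limit set of Hausdorff dimension $s$, and has no
classical subgroup of index at most $m$, in any dimension $n\geq3$.
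\end{theo}

\dem Let $r_-<r_+$ be the values of $r$ giving equality in the
assumptions of Proposition \ref{prop:dimension} (1) and (2)
respectively. Each of them is the product of $N^{-1/s}$ by a positive
constant depending only on $s$. Since $1<\frac1s<2$, we have
$[r_-,r_+]\subset[\frac{10m}{N^2},\frac1{10N}]$ when $N$ is large
enough. By the continuity of the dimension, some $r\in[r_-,r_+]$ gives
$\dim\Lambda=s$, and Proposition \ref{prop:nonclassical} applies. \cqfd

Theorem \ref{theo:main} is obtained by applying this result with
$m(g-1)$ in place of $m$, and by passing to a subgroup of index $g-1$,
which has rank $g$.

\medskip\noindent{\bf Proof of Corollary \ref{coro:example}. } We have
$N=10001$ and $r=10^{-7}$, so that $\frac{10}{N^2}\leq r\leq\frac1{10N}$,
and the group is not classical by Proposition
\ref{prop:nonclassical}. Since $128\,N^2\,(2r^2)^{3/4}<0.69$, Proposition
\ref{prop:dimension} (1) applies with $s=\frac34$. \cqfd

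\section{Balanced points on closed geodesics}
\label{sect:balanced}

Let $s\in\;]0,\frac12[$, let $\Ga$ be a torsion free discrete group of
isometries of $\hn$ with $\delta_\Ga<s$, and let us fix $o\in\hn$. The
function
$$
G(y)=\sum_{\ga\in\Ga}\big(\cosh d(y,\ga o)\big)^{-s}
$$
is finite and $\Ga$-invariant, and $\ln G$ is $s$-Lipschitz.

Let $L$ be the translation axis of a nontrivial element of $\Ga$,
parametrized by arclength. For $p\in\hn$, let $\rho(p)=d(p,L)$, and let
$L(\tau(p))$ be the orthogonal projection of $p$ on $L$. Let $\nu$ be the
measure on $\RR$ which is the sum, over $\ga\in\Ga$, of the Dirac masses at
$\tau(\ga o)$ with weights $(\cosh\rho(\ga o))^{-s}$, and let
$$
f_L(t)=\int_\RR e^{-s|\tau-t|}\,d\nu(\tau)\,.
$$
Since $\cosh d(L(t),p)=\cosh\rho(p)\,\cosh(\tau(p)-t)$, we have
\begin{equation}\label{eq:fG}
f_L(t)\leq G(L(t))\leq2^sf_L(t)\,.
\end{equation}
The function $f_L$ is positive, continuous and periodic. We say that
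$(L,x)$ is a {\it balanced pair} if $x=L(t)$ where $f_L$ attains its
minimum at $t$. We then denote by $H(L,x)$ the hyperplane perpendicular
to $L$ at $x$, and by $S(L,x)$ its sphere. Every axis carries a balanced
pair, and $\Ga$ preserves the set of balanced pairs. Given such a pair,
we will parametrize $L$ so that $x=L(0)$, and write $f_0=f_L(0)$.

The next lemma says that $\nu$ does not concentrate near a minimum
point. For $\alpha\in[0,1[$, let
$$
J(\alpha)=s\int_0^{+\infty}e^{-s\tau}(1-e^{-\tau})^{-\alpha}\,d\tau<+\infty\,.
$$

\begin{lemm}\label{lem:minimum}
Let $(L,x)$ be a balanced pair. Then $\nu(\{0\})=0$ and, for all $R>0$ and
$\alpha\in[0,1[$ and for both signs,
\begin{align}
\int_{\pm\tau\geq R}e^{-s|\tau|}\,d\nu&\geq\frac{f_0}2\,e^{-2sR}\,,
\label{eq:far}\\
\int_\RR e^{-s|\tau|}(1-e^{-|\tau|})^{-\alpha}\,d\nu&\leq J(\alpha)\,f_0\,.
\label{eq:near}
\end{align}
\end{lemm}

\dem Let $m_\pm=\int_{\pm\tau>0}e^{-s|\tau|}\,d\nu$ and $m_0=\nu(\{0\})$. For
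every $t\geq0$, we have
$$
f_L(t)=e^{-st}(m_-+m_0)+e^{st}m_+-2\int_{]0,t]}\sinh(s(t-\tau))\,d\nu\,.
$$
As $f_L(t)\geq f_0$, letting $t$ tend to $0$ gives $m_+\geq m_-+m_0$. By
symmetry $m_-\geq m_++m_0$, so that $m_0=0$ and $m_\pm=\frac{f_0}2$. The
inequality $f_L(t)\geq f_0$ now reads
\begin{equation}\label{eq:domination}
2\int_{]0,t]}\sinh(s(t-\tau))\,d\nu\leq f_0\,(\cosh(st)-1)\,.
\end{equation}

Take $t=2R$. For $\tau\leq R$, we have $\sinh(s(2R-\tau))\geq
e^{s(R-\tau)}\sinh(sR)$. Hence
$\int_{]0,R]}e^{-s\tau}\,d\nu\leq f_0\,e^{-sR}\sinh(sR)
=\frac{f_0}2(1-e^{-2sR})$. Subtracting this from $m_+$, and arguing
symmetrically for $\tau<0$, we obtain Equation \eqref{eq:far}.

Let $\sigma>s$. Multiplying Equation \eqref{eq:domination} by $e^{-\sigma
t}$ and integrating over $t\geq0$ gives
$$
\frac{2s}{\sigma^2-s^2}\int_{\tau>0}e^{-\sigma\tau}\,d\nu
\leq\frac{s^2\,f_0}{\sigma(\sigma^2-s^2)}\,.
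$$
By symmetry, we thus have $\int_\RR e^{-\sigma|\tau|}\,d\nu\leq
s\,f_0\int_0^{+\infty}e^{-\sigma\tau}\,d\tau$, and this also holds for
$\sigma=s$. Equation \eqref{eq:near} follows, since the Taylor
coefficients of $y\mapsto(1-y)^{-\alpha}$ are nonnegative. \cqfd

Let $H=H(L,x)$. For $y\in H$ at distance $u$ from $x$, and for $p\in\hn$
with $\rho=\rho(p)$ and $\tau=\tau(p)$, a computation in the hyperboloid
model gives
$$
\cosh d(y,p)=\cosh u\,\cosh\rho\,\cosh\tau-\sinh u\,\sinh\rho\,\cos\theta
$$
for some angle $\theta$. Therefore
\begin{equation}\label{eq:trigo}
(\cosh\tau-1)\cosh\rho\leq\frac{\cosh d(y,p)}{\cosh u}
\leq(\cosh\tau+1)\cosh\rho\,.
\end{equation}
Note that $2\cosh\tau\pm2=e^{|\tau|}(1\pm e^{-|\tau|})^2$. Equation
\eqref{eq:near} with $\alpha=2s$, which is where the assumption
$s<\frac12$ enters, gives
\begin{equation}\label{eq:total}
\int_\RR(2\cosh\tau-2)^{-s}\,d\nu\leq J(2s)\,f_0\,.
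\end{equation}
The equations \eqref{eq:trigo} and \eqref{eq:total} have two immediate
consequences. Firstly,
\begin{equation}\label{eq:decay}
G(y)\leq2^sJ(2s)\,f_0\,\big(\cosh d(x,y)\big)^{-s}
\qquad\text{for every } y\in H\,.
\end{equation}
Secondly, each orbit point within distance $c$ of $H$ contributes at
least $(2\cosh c)^{-s}$ to the integral in Equation
\eqref{eq:total}. There are hence only finitely many such points, so
that {\it the family $(\ga H)_{\ga\in\Ga}$ is locally finite}.

Now let $z\in S(L,x)$. Choose an upper halfspace model in which
$z=\infty$, and denote by $h$ the Euclidean height. When $y$ tends to $z$
along the ray from $x$, the middle term of Equation \eqref{eq:trigo}
tends to $h(x)/h(p)$. Hence
\begin{equation}\label{eq:heights}
\frac{(2\cosh\tau+2)^{-s}}{(\cosh\rho)^s}
\leq\Big(\frac{h(p)}{2\,h(x)}\Big)^s
\leq\frac{(2\cosh\tau-2)^{-s}}{(\cosh\rho)^s}\,.
\end{equation}
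In particular, the Eisenstein series $\sum_{\ga\in\Ga}h(\ga o)^s$
converges. Let $\mu_z$ be the probability measure on $\Ga o$ whose masses
are proportional to the terms of this series. It depends on $z$, but
neither on the model nor on the pair $(L,x)$.

Given $R>0$, the {\it caps} of $(L,x)$ are the two halfspaces
$K_\pm=\{p\in\hn:\pm\tau(p)\geq R\}$.

\begin{lemm}\label{lem:caps}
There exist $R,\beta>0$, depending only on $s$, such that for every
balanced pair $(L,x)$ and every $z\in S(L,x)$, we have
$$
\mu_z(K_+)>\beta\,,\qquad\mu_z(K_-)>\beta\,,\qquad
\mu_z\big(\hn-(K_+\cup K_-)\big)<\beta\,.
$$
If $s=\frac1{12}$, we may take $R=\ln7$ and $\beta=\frac13$.
\end{lemm}

\dem By the equations \eqref{eq:heights}, \eqref{eq:far} and
\eqref{eq:total}, we have
\begin{equation}\label{eq:capmass}
\mu_z(K_\pm)\geq\frac{(1+e^{-R})^{-2s}\,e^{-2sR}}{2\,J(2s)}
=\frac1{2\,(e^R+1)^{2s}\,J(2s)}\,.
\end{equation}
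If $R\leq1$, this is larger than $\beta=\frac1{8J(2s)}$. The sum over $\Ga o$
of the left hand side of Equation \eqref{eq:heights} is at least
$4^{-s}f_0$. For $|\tau|<R$, we have $(1-e^{-|\tau|})^{-2s}\leq
R^{\frac12-s}(1-e^{-|\tau|})^{-s-\frac12}$. By Equation \eqref{eq:near}, the
complement of the caps hence has measure at most
$4^sR^{\frac12-s}J(s+\frac12)$, which is less than $\beta$ when $R$ is small
enough.

Assume that $s=\frac1{12}$. Since $w^{1/3}-1\leq\frac13(w-1)$ for $w\geq1$,
the change of variable $y=e^{-\tau}$ gives
$$
J\Big(\frac16\Big)\leq1+\frac1{36}\int_0^1\big((1-y)^{-\frac12}-1\big)\frac{dy}y
=1+\frac{\ln2}{18}<1.04\,.
$$
For $R=\ln7$, the right hand side of Equation \eqref{eq:capmass} is thus at
least $\frac1{2.08\sqrt2}>\frac13$. The third inequality then follows from
the first two. \cqfd

From now on, $R$ is the constant given by this lemma.

\begin{prop}\label{prop:crossing}
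There exists $D>0$, depending only on $s$, such that if $(L,x)$ and
$(L',x')$ are balanced pairs whose spheres meet, then $d(x,x')\leq D$. If
$s=\frac1{12}$, we may take $D=3$, and furthermore $S(L',x')$ then
separates the endpoints of $L$.
\end{prop}

\dem We use an upper halfspace model in which a common point $z$ of the
two spheres is $\infty$. The hyperplanes $H=H(L,x)$ and $H'=H(L',x')$ are
then vertical. Let $\kappa=h(x)$, let $c\in\RR^{n-1}$ be the point below
$x$, and let $q=\tanh\frac R2$. The endpoints of $L$ are
$\xi_\pm=c\pm\kappa\,v$, where $v$ is a unit normal vector to $H$. The cap
$K_\pm$ is the Euclidean halfball having as a diameter the segment
between $c\pm q\kappa\,v$ and $c\pm q^{-1}\kappa\,v$. Hence, for the
Euclidean distance,
\begin{enumerate}
\item[(i)] $K_+$ and $K_-$ lie on opposite sides of $H$, at distance at
least $q\kappa$ from $H$;
\item[(ii)] every point of $K_\pm$ is within distance $q^{-1}\kappa$ of $c$,
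and within distance $(q^{-1}-1)\kappa$ of $\xi_\pm$.
\end{enumerate}
We use the same notation with primes for $(L',x')$.

Lemma \ref{lem:caps} applies to both pairs, with the same measure
$\mu_z$. Therefore each cap of either pair meets at least one cap of the
other pair. Up to reversing the orientation of $L'$, there hence exist
$p_+\in K_+\cap K'_+$ and $p_-\in K_-\cap K'_-$. By (i) and (ii), we have
$2q\kappa\leq\|p_+-p_-\|\leq2q^{-1}\kappa'$. By symmetry, and again by (ii),
$$
q^2\leq\frac{\kappa'}{\kappa}\leq q^{-2}\qquad\text{and}\qquad
\|c-c'\|\leq q^{-1}(\kappa+\kappa')\,.
$$
Consequently,
$$
\cosh d(x,x')=1+\frac{\|c-c'\|^2+(\kappa-\kappa')^2}{2\kappa\kappa'}
\leq1+\frac12(1+q^{-2})(q+q^{-1})^2\,,
$$
which proves the first assertion.

If $R=\ln7$, then $q=\frac34$, and this bound is less than $8<\cosh3$. The
points $p_+$ and $p_-$ lie on opposite sides of $H'$, at distance at least
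$q\kappa'\geq q^3\kappa=\frac{27}{64}\kappa$ from $H'$, while
$\|p_\pm-\xi_\pm\|\leq\frac13\kappa$. Hence $\xi_+$ and $\xi_-$ lie strictly on
opposite sides of $H'$. \cqfd

\begin{prop}\label{prop:short}
There exists $\epsilon>0$, depending only on $s$, such that the following
holds. If $(L,x)$ and $(L',x')$ are balanced pairs with $L\neq L'$, and if
$L$ is the axis of an element $\ga\in\Ga$ with $\ell(\ga)\leq\epsilon$, then
$S(L,x)$ and $S(L',x')$ are disjoint.
\end{prop}

\dem Choose $u\geq D$ such that $(\cosh u)^s>(4e^{D+1})^sJ(2s)$, and let
$\epsilon=1/\cosh u$. Let $f_0$ and $f'_0$ be the minima of $f_L$ and
$f_{L'}$. Assume that the two spheres meet. Then $d(x,x')\leq D$ by
Proposition \ref{prop:crossing}, so that by Equation \eqref{eq:fG},
$$
f'_0\geq2^{-s}G(x')\geq(2e^D)^{-s}G(x)\geq(2e^D)^{-s}f_0\,.
$$
Since $L'\neq L$, there is a point $y'\in L'$ at distance exactly $u$ from
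$L$. The hyperplanes $\ga^kH(L,x)$ are perpendicular to $L$ and spaced
$\ell(\ga)$ apart. Sliding $y'$ parallel to $L$, we hence reach a point $y$
of one of them, with $d(y,\ga^kx)=u$ and $d(y,y')\leq\ell(\ga)\cosh
u\leq1$. By the equations \eqref{eq:fG} and \eqref{eq:decay},
$$
f'_0\leq G(y')\leq e^s\,G(y)\leq(2e)^sJ(2s)\,(\cosh u)^{-s}f_0\,.
$$
These two estimates contradict the choice of $u$. \cqfd

\section{Classical fundamental domains for small exponents}
\label{sect:classical}

We now assemble the spheres of balanced pairs into tame systems. The
required local finiteness has been established after Equation
\eqref{eq:decay}. We will repeatedly use the fact that a nontrivial
element of $\Ga$ preserving $L$ translates it, and hence maps $S(L,x)$ to
a disjoint sphere.

\medskip\noindent{\bf Proof of Theorem \ref{theo:sharp}. } The group
$\Ga_{N,r}$ contains an element of translation length $N^{-2}$. Hence
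Theorem \ref{theo:family} gives $\delta_n(\epsilon)\leq\frac12$ for all
$\epsilon>0$ and $n\geq3$.

Conversely, fix $s\in\;]0,\frac12[$, and let $\epsilon$ be given by
Proposition \ref{prop:short}. Let $\Ga$ be a discrete free group of rank
$2$ with $\delta_\Ga<s$, containing a nontrivial element $\ga_0$ with
$\ell(\ga_0)\leq\epsilon$. It suffices to prove that $\Ga$ is classical.

Let $(L,x)$ be a balanced pair on the axis of $\ga_0$. By Proposition
\ref{prop:short}, the sphere $S(L,x)$ is disjoint from its images by the
nontrivial elements of $\Ga$. Its orbit is thus a tame system $\Sys$,
which cuts $\ga_0$. The action on $T_\Sys$ has trivial edge stabilizers and
no global fixed point. Its vertex stabilizers are therefore proper free
factors of $\Ga$, and so they are trivial or infinite cyclic.

In each orbit of vertices with nontrivial stabilizers, choose a
component $Y$, and choose a balanced pair $(L_Y,x_Y)$ on the axis of its
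stabilizer $\Ga_Y$. The line $L_Y$ lies in the closure of the convex set
$Y$, hence it is not a translate of $L$. By Proposition \ref{prop:short},
the sphere $S(L_Y,x_Y)$ meets no sphere of $\Sys$. The hyperplane
$H(L_Y,x_Y)$ is hence contained in $Y$.

If two translates of these new spheres meet, then their hyperplanes lie
in the same component. They thus come from the same $Y$, and differ by
an element of a conjugate of $\Ga_Y$. This element translates the
corresponding axis, hence it has to be trivial. Adding the new orbits to
$\Sys$ therefore gives a tame system. It cuts every nontrivial element by
Lemma \ref{lem:tame} (1), and we conclude by Lemma \ref{lem:tame}
(2). \cqfd

\noindent{\bf Proof of Theorem \ref{theo:small}. } Let $s=\frac1{12}$. Let
$\Sys$ be a tame system consisting of spheres of balanced pairs, for
instance the empty one. Assume that the set $U$ of the nontrivial
elements of $\Ga$ that are not cut by $\Sys$ is nonempty. We are going to
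enlarge $\Sys$.

Choose $\ga_0\in U$ with $\ell(\ga_0)\leq1+\inf_U\ell$, and a balanced pair
$(L,x)$ on its axis. Let $S=S(L,x)$. No sphere of $\Sys$ separates the
endpoints of $L$. By the last assertion of Proposition
\ref{prop:crossing}, the sphere $S$ therefore meets no sphere of
$\Sys$. Let $Y$ be the component containing $H(L,x)$.

Assume that $\ga S$ meets $S$ for some $\ga\in\Ga-\{1\}$. Then $\ga Y=Y$, so
that $\ga\in U$ by Lemma \ref{lem:tame} (1). By Proposition
\ref{prop:crossing}, we have $d(x,\ga x)\leq3$, and hence
$d(x,\ga_0x)=\ell(\ga_0)\leq4$. If the subgroup generated by $\ga_0$ and $\ga$
were not cyclic, it would be free on these two elements. It would then
have at least $3^k$ elements moving $x$ by at most $4k$, for every $k$,
giving $\delta_\Ga\geq\frac{\ln3}4>\frac1{12}$. This subgroup is thus cyclic,
and $\ga$ preserves $L$. But then $\ga S$ is disjoint from $S$, a
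contradiction.

Consequently $\Sys'=\Sys\cup\Ga S$ is again a tame system of spheres of
balanced pairs, and it cuts $\ga_0$. Let us check that this process
stops. Define the complexity of $\Sys$ as the sum, over the orbits of
vertices of $T_\Sys$, of $\max\{2k-1,0\}$, where $k$ is the rank of the
vertex stabilizer. It is finite for the empty system. Passing from
$\Sys$ to $\Sys'$ splits the stabilizer $\Ga_Y$ over the trivial group, and
leaves the other orbits of vertices unchanged. This splitting is
nontrivial, since $\ga_0$ fixes a vertex of $T_\Sys$ but no vertex of
$T_{\Sys'}$. Hence $\Ga_Y$, of rank $k$, is replaced either by one group of
rank $k-1$, or by two nontrivial groups whose ranks add up to $k$. In both
cases the complexity decreases.

After finitely many steps, we reach a tame system which cuts every
nontrivial element, and Lemma \ref{lem:tame} (2) concludes the
proof. \cqfd

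\end{document}
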